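# Compressibility is the only obstruction to tightness in II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A II₁ factor $M$ is *tight* if it has hyperfinite subfactors $R_0,R_1$ such that the bimodule ${}_{R_0}L^2M_{R_1}$ is irreducible. Popa showed that a compressible subalgebra cannot belong to such a pair. We prove that there is no other obstruction: either a separable II₁ factor is tight, or all its AFD subalgebras are compressible. We deduce that tightness, thinness and weak thinness are equivalent, and that all separable II₁ factors with a Cartan subalgebra or property Gamma are tight. We also deduce Popa's compressibility conjecture, for the free group factors and for all separable II₁ factors with positive 1-bounded entropy.

## 0. Introduction

This paper is about the ways a II₁ factor $M$ can be built from two approximately finite dimensional (AFD) subalgebras. Following Ge and Popa [GP96], $M$ is *thin* if $\operatorname{sp}PQ$ is dense in $L^2M$ for some AFD subalgebras $P,Q\subset M$. We call $M$ *weakly thin* if ${}_PL^2M_Q$ is finitely generated for some such pair. The strongest property of this kind is Popa's *tightness* ([P19a], [P19b]), which asks for hyperfinite subfactors $R_0,R_1\subset M$ with $R_0\vee R_1^{op}=\mathcal B(L^2M)$.

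In [P25], Popa found an obstruction to tightness that is expressed in the operator norm. A W\*-subalgebra $Q\subset M$ is *compressible* if the trace $\tau$ on $Q$ can be approximated in completely bounded norm by maps $x\mapsto\frac1K\sum_{i=1}^Ku_ixu_i^*$, with $u_i\in\mathcal U(M)$. He proved that in this case ${}_PL^2M_Q$ has a non-zero coarse part for every AFD $P\subset M$. Our main result is that a single non-compressible AFD subalgebra already forces tightness.

**0.1. Theorem.** *For a II₁ factor $M$ with separable predual, the following are equivalent.*

1. *$M$ is tight.*
2. *$M$ is thin.*
3. *$M$ is weakly thin.*
4. *There are AFD subalgebras $P,Q\subset M$ such that ${}_PL^2M_Q$ does not contain $(L^2P\,\overline\otimes\,L^2Q)^{\oplus\infty}$.*
5. *Some AFD subalgebra of $M$ is not compressible.*

The implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ are elementary. To our knowledge, none of their converses was known. The proof also gives a converse to the main theorem of [P25] for a single subalgebra, which need not be AFD.

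**0.2. Theorem.** *A W\*-subalgebra $Q$ of a separable II₁ factor $M$ is compressible if and only if, for every hyperfinite subfactor $P\subset M$, there are unitaries of $M$ arbitrarily $\|\ \|_2$-close to the coarse part of ${}_PL^2M_Q$.*

Theorem 0.1 has consequences in both directions. The first is a large supply of tight factors.

**0.3. Corollary.** *A separable II₁ factor $M$ is tight in each of the following cases.*

$1^\circ$ *$M$ has a diffuse quasi-regular AFD subalgebra, for instance a Cartan subalgebra.*

$2^\circ$ *$M$ has property Gamma.*

$3^\circ$ *$M$ has a MASA of finite multiplicity.*

$4^\circ$ *$M=LG$, where $G$ has amenable subgroups $H_0,H_1$ with $H_0\backslash G/H_1$ finite, for instance $G=PGL_n(\mathbb Q)$, $n\ge2$.*

$5^\circ$ *$M$ has a tight tensor factor, or is generated by an increasing sequence of tight subfactors.*

The second is that known indecomposability theorems now give operator norm estimates. For the free group factors, the next statement is the compressibility conjecture (3.2.3 in [P25]).

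**0.4. Corollary.** *If a separable II₁ factor $M$ has positive 1-bounded entropy, then every amenable W\*-subalgebra of $M$ is compressible. This applies to $M=L\mathbb F_t$, $1<t\le\infty$.*

The main implication, $(5)\Rightarrow(1)$, is proved in two steps. Non-compressibility is witnessed on projections that may have very small trace. We first patch these witnesses into pairs of matrix subalgebras over which a fixed proportion of any family of unitaries spans a bimodule much smaller than the coarse one. We then use this saving in dimension to imitate an average over many unitary conjugates of the pair by a single, randomly chosen, conjugate.

Several ingredients come from earlier work. The plan of building a tight pair recursively from a mean ergodic property is Popa's ([P19a], [P19b]), as are local quantization and patching by maximality ([P81], [P86]). The mean ergodic property we need is due to Das and Peterson [DP22]. Our sampling estimate adapts the second moment proof of the decoupling theorems of quantum information theory ([HHWY08], [DBWR14]).

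Section 1 contains the facts on compressibility that give $(4)\Rightarrow(5)$. Section 2 carries out the first step and proves Theorem 0.2. Section 3 carries out the second step and proves Theorem 0.1 and its corollaries. Section 4 contains remarks and problems.

## 1. Compressibility and coarse multiplicity

We refer to [AP17] for basic facts on II₁ factors. All W\*-algebras have separable predual, and subalgebras are unital unless we say otherwise.

**1.1. Definitions.** Let $M$ be a II₁ factor and $P,Q\subset M$ be W\*-subalgebras. We let $x\otimes y^{op}$ act on $L^2M$ by $\xi\mapsto x\xi y$.

$1^\circ$ The *coarse part* of ${}_PL^2M_Q$ is the largest sub-bimodule on which this action extends to a normal representation of $P\,\overline\otimes\,Q^{op}$. Its orthogonal complement is disjoint from $L^2P\,\overline\otimes\,L^2Q$.

$2^\circ$ An *average* is a map $T=\frac1K\sum_{i=1}^K\operatorname{Ad}u_i$, with $u_i\in\mathcal U(M)$. A composition of averages is an average. We put
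$$\varphi_T(x\otimes y^{op})=\tau(xT(y))=\frac1K\sum_i\langle xu_iy,u_i\rangle .$$

$3^\circ$ Writing $\tau$ also for the map $x\mapsto\tau(x)1$, we put
$$\kappa(Q\subset M)=\inf_T\|(T-\tau)|_Q\|_{cb},$$
where $T$ runs over all averages. Thus $Q$ is compressible exactly when $\kappa(Q\subset M)=0$.

$4^\circ$ A *dyadic subfactor* is a subalgebra isomorphic to $\mathbb M_{2^k}(\mathbb C)$, $k\ge1$. Every finite dimensional subalgebra of $M$ lies in a hyperfinite subfactor, hence in the weak closure of an increasing sequence of dyadic subfactors.

The first lemma is a quantitative form of (1.3.4° in [P25]).

**1.2. Lemma.** *Let $Q\subset M$ be AFD. For every $n\geq1$, the factor $M^{1/n}$ has an AFD subalgebra $Q_n$ with $\kappa(Q_n\subset M^{1/n})\ge\kappa(Q\subset M)$.*

*Proof.* Adjoining to $Q$ a MASA of $Q'\cap M$ gives a diffuse AFD algebra and does not decrease $\kappa$. So we may assume that $Q$ contains a partition of unity $q_1,\dots,q_n$ with $\tau(q_i)=1/n$.

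Let $\tau_i$ be the normalized trace of $q_iMq_i$, and let $T_i$ be an average on $q_iMq_i$. Taking direct sums of the unitaries involved, with all choices of signs, shows that $x\mapsto\sum_iT_i(q_ixq_i)$ is an average on $M$. On $Q$, its cb-distance to $x\mapsto\sum_i\tau_i(q_ixq_i)q_i$ is at most $\max_i\|(T_i-\tau_i)|_{q_iQq_i}\|_{cb}$.

Averaging further over $n$ consecutive powers of a unitary that cyclically permutes the $q_i$ turns the latter map into $\tau$. Hence $\kappa(Q\subset M)\le\max_i\kappa(q_iQq_i\subset q_iMq_i)$. $\square$

We next refine (Theorem 0.1 in [P25]) so as to count multiplicity.

**1.3. Proposition.** *Let $P,Q\subset M$ with $P$ AFD, and let $\mathcal H$ be the coarse part of ${}_PL^2M_Q$.*

$1^\circ$ $\inf_{u\in\mathcal U(M)}\operatorname{dist}(u,\mathcal H)^2\le\kappa(Q\subset M)$.

$2^\circ$ *If $M$ is non-amenable and $Q$ is compressible, then $\mathcal H\simeq(L^2P\,\overline\otimes\,L^2Q)^{\oplus\infty}$.*

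*Proof.* Let $T$ be the average over $u_1,\dots,u_K$, and suppose $\|(T-\tau)|_Q\|_{cb}\le\varepsilon$. Let $w_1,\dots,w_k\in\mathcal U(M)$. Since $P$ is AFD, its left action and the right action of $M$ define a representation of $P\otimes_{\min}M^{op}$ [EL77]. So
$$\Omega(e_{ab}\otimes x\otimes y^{op})=k^{-1}\tau(w_a^*xw_by)$$
defines a state on $\mathbb M_k\otimes P\otimes_{\min}M^{op}$.

On $\mathbb M_k\otimes P\otimes_{\min}Q^{op}$, consider the state $\psi=\Omega\circ(\mathrm{id}\otimes T^{op})$ and the normalized product trace $\tilde\tau$. The state $\psi$ is given by the unit vector
$$(kK)^{-1/2}(w_au_i)_{a,i}\in\mathbb C^k\otimes(L^2M)^{\oplus K}.$$
Let $\psi^{co}$ be the functional given by the projection of this vector onto $\mathbb C^k\otimes\mathcal H^{\oplus K}$. By disjointness, and by comparing $\psi$ with $\Omega\circ(\mathrm{id}\otimes\tau)$, we get
$$\|\psi^{co}-\tilde\tau\|+\|\psi-\psi^{co}\|=\|\psi-\tilde\tau\|\le\varepsilon+k^{-1}\sum_{a\ne b}\|E_P(w_bw_a^*)\|_2 .\tag{1.3.1}$$

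For $k=1$ and $w_1=1$, this gives $\frac1K\sum_i\operatorname{dist}(u_i,\mathcal H)^2\le\varepsilon$, which proves $1^\circ$.

Suppose $2^\circ$ fails. Then $\mathcal A=P\,\overline\otimes\,Q^{op}$ has a central projection $z\neq0$ with $d=\dim_{\mathcal A}z\mathcal H<\infty$. Fix $\varepsilon>0$, then $T$ as above, and let $k$ be arbitrary. No corner of $M$ embeds into $P$, so (Section 2 in [P03]) allows us to choose the $w_a$ recursively so that the right side of (1.3.1) is at most $2\varepsilon$.

The support of $\psi^{co}(z\,\cdot)$ in $\mathbb M_k\otimes\mathcal A$ has trace at most
$$\dim_{\mathbb M_k\otimes\mathcal A}\big(\mathbb C^k\otimes(z\mathcal H)^{\oplus K}\big)=Kd/k.$$
Evaluating $\psi^{co}-\tilde\tau$ on the complement of this support in $z$ gives $\tilde\tau(z)\le Kd/k+2\varepsilon$. Letting $k\to\infty$ and then $\varepsilon\to0$, we get $z=0$, a contradiction. $\square$

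## 2. From non-compressibility to singularity

A cb-norm is computed using arbitrary states on matrix algebras, whereas a matrix subalgebra of $M$ carries only its trace. The following lemma passes from the former to the latter, with a loss that does not depend on the dimension. Its norms are taken with respect to $\operatorname{Tr}\otimes\tau$.

**2.1. Lemma.** *Let $Q$ be a tracial W\*-algebra, $0<\delta\le1$, and $J\in L^1(\mathbb M_K\otimes Q)_+$ with $(\mathrm{id}\otimes\tau)(J)=1$. Assume that*
$$\|r(J-1)r\|_1\le\delta\operatorname{Tr}(r)$$
*for all diagonal projections $r\in\mathbb M_K$. Then $\|\lambda^{1/2}(J-1)\lambda^{1/2}\|_1\le68\,\delta^{1/4}$ for every positive diagonal matrix $\lambda$ with $\operatorname{Tr}\lambda=1$.*

*Proof.* We may assume that $\lambda$ is invertible. For $l\ge0$, let $r_l$ be its spectral projection for $(4^{-l-1},4^{-l}]$. Put $d_l=\operatorname{Tr}r_l$ and $m_l=4^{-l}d_l$, so that $\sum_lm_l\le4$.

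Write $X_l=J^{1/2}r_l=U_l|X_l|$ with $U_l^*U_l=r_l$, which is possible in a finite algebra. Put $U=\sum_lU_l$. We have $\|X_l\|_2^2=d_l$, and the Powers–Størmer inequality gives $\|X_l-U_l\|_2^2\le\delta d_l$. Thus $J^{1/2}\lambda^{1/2}$ and $U\lambda^{1/2}$ are unit vectors at distance at most $2\sqrt\delta$, and so
$$\|\lambda^{1/2}(J-U^*U)\lambda^{1/2}\|_1\le4\sqrt\delta .\tag{2.1.1}$$

The diagonal blocks of $U^*U-1$ vanish. For $l<l'$ we have $\|U_l^*U_{l'}\|_1\le d_l$. Applying the hypothesis to $r_l+r_{l'}$, we also have
$$\|U_l^*U_{l'}\|_1\le\|r_lJr_{l'}\|_1+2\sqrt{\delta d_ld_{l'}}\le2\sqrt\delta\,(d_l+d_{l'}).$$
Multiplying these two bounds by $2^{-l-l'}$ and summing over the pairs with $l'-l=k$, we obtain
$$\|\lambda^{1/2}(U^*U-1)\lambda^{1/2}\|_1\le2\sum_{k\ge1}\min\{4\cdot2^{-k},\,16\sqrt\delta\,2^k\}\le64\,\delta^{1/4}.$$
For the last inequality, note that each minimum is at most $8\delta^{1/4}$ and that the sum splits into two geometric progressions. Adding (2.1.1) finishes the proof. $\square$

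For the rest of this section, fix $0<\kappa\le2$ and put
$$\delta=(\kappa/136)^4,\qquad\eta=\kappa^2/200,\qquad c_0=\delta\eta .$$

**2.2. Lemma.** *Let $N$ be a II₁ factor, $Q$ a tracial W\*-algebra, and $S:Q\to N$ a normal unital completely positive map. Put $\Psi=S-\tau$. Let $p\in N$ be a projection with $\|p\Psi(\cdot)p\|_{cb}>\kappa/2$. Then there is a matrix algebra $D\subset pNp$, with unit $0\ne1_D\le p$, such that the functional $x\otimes y^{op}\mapsto\tau(x\Psi(y))$ has norm greater than $\delta\tau(1_D)$ on $D\otimes Q^{op}$.*

*Proof.* There are $\kappa'>\kappa/2$ and a self-adjoint contraction $x=(x_{kl})\in\mathbb M_K(Q)$ such that $(p\Psi(x_{kl})p)_{k,l}$ has a non-zero spectral projection for $[\kappa',\infty)$. Choose a non-zero column partial isometry $(a_k)_k$ with range under this projection. Then $a_k\in pN$, the element $q=\sum_ka_k^*a_k$ is a projection, and
$$\sum_{k,l}a_k^*\Psi(x_{kl})a_l\ge\kappa'q .\tag{2.2.1}$$

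Any finite family of self-adjoint elements becomes nearly scalar, in operator norm, on some non-zero projection: cut by a spectral projection of the first element, then by one of the compression of the second, and so on. Hence there are non-zero projections $q_i\le q$ and scalars $\lambda_{kl}$ with
$$\|q_ia_k^*a_lq_i-\lambda_{kl}q_i\|\to0.$$
The matrix $\lambda$ is positive and has trace $1$. After a change of basis in $\mathbb C^K$, it is diagonal, with entries $\lambda_k$. If $\lambda_k=0$ then $\|a_kq_i\|\to0$, and we discard this index.

The row $Z_i=(\lambda_k^{-1/2}a_kq_i)_k$ satisfies $\|Z_i^*Z_i-1\otimes q_i\|\to0$. Let $(v_k)_k$ be its polar part. For large $i$ we have $v_k\in pN$ and $v_k^*v_l=\delta_{kl}q_i$, and (2.2.1) gives
$$\sum_{k,l}\sqrt{\lambda_k\lambda_l}\;\tau(v_k^*\Psi(x_{kl})v_l)>\tfrac\kappa2\,\tau(q_i).\tag{2.2.2}$$

Let $J$ be the density of the normal positive functional
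$$(y_{kl})\mapsto\tau(q_i)^{-1}\sum_{k,l}\tau(v_k^*S(y_{kl})v_l).$$
Then $(\mathrm{id}\otimes\tau)(J)=1$. The same formula with $\tau$ in place of $S$ gives $\operatorname{Tr}\otimes\tau$. So (2.2.2) implies $\|\lambda^{1/2}(J-1)\lambda^{1/2}\|_1>\kappa/2=68\,\delta^{1/4}$.

By Lemma 2.1, some diagonal projection $r=\sum_{k\in I}e_{kk}$ satisfies $\|r(J-1)r\|_1>\delta|I|$. Put $D=\operatorname{sp}\{v_kv_l^*\mid k,l\in I\}$. The map $e_{kl}\otimes y\mapsto v_lv_k^*\otimes y^{op}$ is a \*-anti-isomorphism of $r\mathbb M_Kr\otimes Q$ onto $D\otimes Q^{op}$. The norm in the statement therefore equals $\tau(q_i)\|r(J-1)r\|_1$, which is greater than $\delta\tau(1_D)$. $\square$

**2.3. Proposition.** *Let $Q\subset M$ satisfy $\kappa(Q\subset M)\ge\kappa$, and let $T_1,T_2,\dots$ be averages. There are mutually commuting dyadic subfactors $P_j\subset M$ and self-adjoint elements $y_j\in P_j\otimes Q^{op}$ such that*
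$$\|y_j\|\le2,\qquad\varphi_{T_j}(y_j)>c_0,$$
*and the $y_j$ are mutually orthogonal with respect to $\tau\otimes\tau$.*

*Proof.* Assume $P_1,\dots,P_{j-1}$ have been chosen, and let $N$ be their relative commutant in $M$. The expectation $E_N$ is an average, hence so is $S=E_N\circ T_j$. Note that $\varphi_S=\varphi_{T_j}$ on $N\otimes Q^{op}$. Put $\Psi=(S-\tau)|_Q$.

We claim that $\|p\Psi(\cdot)p\|_{cb}>\kappa/2$ for every projection $p\in N$ with $\tau(1-p)\le\eta$. By Dixmier's theorem, there is an average $T'$ with $\|T'(1-p)\|\le2\eta$. Write
$$\Psi=p\Psi p+(1-p)\Psi+p\Psi(1-p).$$
Since $\|\Psi\|_{cb}\le2$, the Cauchy–Schwarz inequality for $T'$ gives
$$\kappa\le\|T'\circ\Psi\|_{cb}\le\|p\Psi(\cdot)p\|_{cb}+4\sqrt{2\eta}.$$
As $4\sqrt{2\eta}=2\kappa/5$, the claim follows.

Take a maximal family of matrix algebras in $N$ that have orthogonal units and satisfy the conclusion of Lemma 2.2. By the claim and that lemma, the sum of their units has trace greater than $\eta$. The same holds for some finite subfamily. Norms of functionals add over direct sums, so we get a finite dimensional $D\subset N$ and a self-adjoint contraction $x\in D\otimes Q^{op}$ with
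$$(\varphi_{T_j}-\tau\otimes\tau)(x)>c_0.$$
By 1.1.4°, this inequality still holds for $x_j=(E_{P_j}\otimes\mathrm{id})(x)$, for a suitable dyadic subfactor $P_j\subset N$.

Put $y_j=x_j-1\otimes(\tau\otimes\mathrm{id})(x_j)$. Since $\varphi_{T_j}$ restricts to $\tau$ on $Q^{op}$, we have $\varphi_{T_j}(y_j)>c_0$. Commuting subfactors are $\tau$-independent, so $y_j$ is orthogonal to $P_i\otimes Q^{op}$ for $i<j$. $\square$

*Proof of Theorem 0.2.* One direction is 1.3.1°. For the other, assume $\kappa=\kappa(Q\subset M)>0$. Apply Proposition 2.3 with $T_j=\operatorname{Ad}u_j$, where $(u_j)$ runs through a countable $\|\ \|_2$-dense subset of $\mathcal U(M)$ and repeats each element infinitely often. Then $P=\bigvee_jP_j$ is a hyperfinite subfactor.

Let $u$ belong to this dense set. Let $\bar y_m$ be the mean of $m$ of the elements $y_j$ for which $u_j=u$. Then $\|\bar y_m\|\le2$ and $\|\bar y_m\|_2\le2/\sqrt m$, so $\bar y_m\to0$ strongly on the coarse part $\mathcal H$ of ${}_PL^2M_Q$. Since $\langle\bar y_mu,u\rangle>c_0$, we get $2\operatorname{dist}(u,\mathcal H)^2\ge c_0$. By density, this holds for all unitaries. $\square$

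**2.4. Definition.** Let $0<c\le1$. A II₁ factor $N$ is *$c$-singular* if, for every average $T$ on $N$ and every $\varepsilon>0$, there are dyadic subfactors $B_0,B_1\subset N$ and a projection $z\in B_0\otimes B_1^{op}$ with
$$(\tau\otimes\tau)(z)\le\varepsilon,\qquad\varphi_T(z)\ge c.$$
By enlarging $B_0$ and $B_1$, we may always take them to have the same, arbitrarily large, size.

**2.5. Corollary.** *If a II₁ factor $N$ has an AFD subalgebra $Q$ with $\kappa(Q\subset N)\ge\kappa$, then $N$ is $(c_0/4)$-singular.*

*Proof.* Apply Proposition 2.3 with all $T_j$ equal to $T$. Put $B_0=P_1\vee\dots\vee P_m$ and $y=\frac1m\sum_{j\le m}y_j$. Then
$$y=y^*,\qquad\|y\|\le2,\qquad\|y\|_2\le2/\sqrt m,\qquad\varphi_T(y)>c_0 .$$
These properties persist if we apply to the second leg of $y$ the expectation onto a large finite dimensional subalgebra of $Q$, and then the expectation onto a suitable dyadic subfactor $B_1\subset N$. So we may assume $y\in B_0\otimes B_1^{op}$.

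Let $z$ be the spectral projection of $y$ for $(c_0/2,2]$. Then $(\tau\otimes\tau)(z)\le16/(mc_0^2)$ and $c_0<c_0/2+2\varphi_T(z)$. It remains to take $m$ large. $\square$

## 3. From singularity to tightness

Let $N$ be a II₁ factor. We write $\|\ \|_{\rm Tr}$ and $\|\ \|_{\rm HS}$ for the trace class and Hilbert–Schmidt norms, and $|\xi\rangle\langle\zeta|$ for the operator $\langle\,\cdot\,,\zeta\rangle\xi$. If $\rho$ is a trace class operator on $L^2N$ and $x,y\in N$, we put
$$\rho^{x,y}=(x\otimes y^{op})\,\rho\,(x\otimes y^{op})^*.$$

Let $B_0,B_1\subset N$ be subfactors with matrix units $(e_{ij})$, $(f_{ij})$ of the same size $n$, and put $\mathcal E=e_{11}(L^2N)f_{11}$. The map $\xi\mapsto(e_{1i}\xi f_{j1})_{i,j}$ identifies $L^2N$ with $\mathbb C^n\otimes\mathbb C^n\otimes\mathcal E$, and $(B_0\vee B_1^{op})'$ with $\mathcal B(\mathcal E)$. Let $\Theta$ be the partial trace over the first two legs:
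$$\Theta(|\xi\rangle\langle\xi|)=\sum_{i,j}|e_{1i}\xi f_{j1}\rangle\langle e_{1i}\xi f_{j1}| .$$
The restriction of the functional $\operatorname{Tr}(\rho\,\cdot)$ to $(B_0\vee B_1^{op})'$ has norm $\|\Theta(\rho)\|_{\rm Tr}$. We denote this number by $\|\rho\|_{B_0,B_1}$. Our goal is to make it small when $\operatorname{Tr}\rho=0$.

We begin with the predual form of the double ergodicity theorem of [DP22]. We include a proof, by a convexity argument familiar from the Choquet–Deny theorem.

**3.1. Lemma** ([DP22]). *Given finitely many trace class operators $\rho$ on $L^2N$ with $\operatorname{Tr}\rho=0$, and $\varepsilon>0$, there are $w_1,\dots,w_K\in\mathcal U(N)$, with $K$ a power of $2$, such that each $\rho$ satisfies*
$$\Big\|K^{-2}\sum_{a,b}\rho^{w_a,w_b}\Big\|_{\rm Tr}\le\varepsilon .$$

*Proof.* Let $\mu$ be a probability measure with full support on a countable group of unitaries that generates $N$. Let $L_w,R_w$ denote left and right multiplication by $w$. Consider the commuting maps
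$$\mathcal P(A)=\sum_w\mu(w)L_w^*AL_w,\qquad\mathcal P'(A)=\sum_w\mu(w)R_w^*AR_w$$
on $\mathcal B(L^2N)$, and suppose that both fix $A$.

Let $g_k$ be a random unitary with law $\mu^{*k}$, and put $h_k=\mathbb E\|A(g_k)\|_2^2$. Since $\mathcal P(A)=A$, a variance computation gives
$$h_{k+1}-h_k=\sum_w\mu(w)\,\mathbb E\|[A,L_w](g_k)\|_2^2 .$$
Each $[A,L_w]$ is fixed by $\mathcal P'$, so the same computation shows that the right side is non-decreasing in $k$. As $(h_k)$ is bounded, the right side vanishes for all $k$. Thus $A$ commutes with all $L_w$, and by symmetry with all $R_w$. So $A$ is a scalar.

By the Hahn–Banach theorem, every $\rho$ with trace zero lies in the closed span of the ranges of $1-\mathcal P_*$ and $1-\mathcal P'_*$. Hence $\iint\rho^{w,w'}d\nu_k(w)\,d\nu_k(w')\to0$ in norm, where $\nu_k=\frac1k\sum_{i<k}\mu^{*i}$. Finally, approximate $\nu_k$ in total variation by a finitely supported measure with dyadic rational weights. $\square$

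In the next two lemmas, a *random vector* is a random unit vector $\alpha\in\mathbb C^n$ whose moments of order at most $4$ agree with those of the uniform distribution on the sphere. By Carathéodory's theorem we may take its law to be finitely supported, so all our probability spaces will be finite. We put
$$e(\alpha)=\sum_i\bar\alpha_ie_{1i},\qquad f(\alpha)=\sum_j\bar\alpha_jf_{j1}.$$

**3.2. Lemma.** *Let $\xi\in N$ with $\|\xi\|_2=1$, and let $g\in\mathcal B(\mathcal E)$ be a projection of rank at most $d$. Let $\alpha^1,\dots,\alpha^s,\beta^1,\dots,\beta^s$ be independent random vectors. Put*
$$\xi_{jk}=e(\alpha^j)\,\xi f(\beta^k),\qquad X=\frac{n^2}{s^2}\sum_{j,k}|\xi_{jk}\rangle\langle\xi_{jk}|,\qquad\sigma=\Theta(|\xi\rangle\langle\xi|).$$
*Then*
$$\mathbb E\|g(X-\sigma)\|_{\rm Tr}\le\Big(\frac{2\|\xi\|^2d}{ns}+\frac d{s^2}\Big)^{1/2}.$$

*Proof.* Put $h=(g\sigma g)^{1/2}$ and $\zeta=(1\otimes1\otimes h^{-1}g)\xi$, where the inverse is taken on the support of $h$. Then $\|h\|_{\rm HS}\le1$ and $\|\zeta\|_2^2=\operatorname{rank}h\le d$. Define $\zeta_{jk}$ in the same way as $\xi_{jk}$, and put $Y=\frac{n^2}{s^2}\sum_{j,k}|\zeta_{jk}\rangle\langle\xi_{jk}|$. Since $gX=hY$ and $\mathbb EX=\sigma$, we have
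$$\|g(X-\sigma)\|_{\rm Tr}\le\|Y-\mathbb EY\|_{\rm HS}.$$

Let $A=(A_{ij})$ be any $n\times n$ matrix of Hilbert–Schmidt operators. The random operator $A_\alpha=n\sum_{i,j}\bar\alpha_i\alpha_jA_{ij}$ has mean $\sum_iA_{ii}$. The fourth moments of the sphere give
$$\mathbb E\|A_\alpha\|_{\rm HS}^2=\frac n{n+1}\Big(\Big\|\sum_iA_{ii}\Big\|_{\rm HS}^2+\|A\|_{\rm HS}^2\Big).$$
So the mean of $s$ independent copies has second moment at most $\|\sum_iA_{ii}\|_{\rm HS}^2+s^{-1}\|A\|_{\rm HS}^2$.

Apply this to $A=|\zeta\rangle\langle\xi|$, first in one leg $\mathbb C^n$ and then in the other. Writing $\operatorname{Tr}_1,\operatorname{Tr}_2$ for the two partial traces, we get
$$\mathbb E\|Y-\mathbb EY\|_{\rm HS}^2\le s^{-1}\big(\|\operatorname{Tr}_1A\|_{\rm HS}^2+\|\operatorname{Tr}_2A\|_{\rm HS}^2\big)+s^{-2}\|A\|_{\rm HS}^2 .$$

Here $\|A\|_{\rm HS}^2\le d$ and $\operatorname{Tr}_1A=\sum_i|e_{1i}\zeta\rangle\langle e_{1i}\xi|$. The Gram matrix of $(e_{1i}\xi)_i$ has norm at most $\|\xi\|^2/n$, because $\|e(\alpha)\xi\|_2^2\le\|\xi\|^2/n$ for every unit vector $\alpha$. Hence $\|\operatorname{Tr}_1A\|_{\rm HS}^2\le\|\xi\|^2d/n$. The same bound holds for $\operatorname{Tr}_2A$. $\square$

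The next lemma shows that random rows, taken from different unitaries, are close to rows of a single unitary. Its error term does not depend on the unitaries involved.

**3.3. Lemma.** *Let $t=m/n\le1/16$ and $p=\sum_{j\le m}e_{jj}$. Let $w_1,\dots,w_m\in\mathcal U(N)$, let $\alpha^1,\dots,\alpha^m$ be independent random vectors, and put*
$$V=\sum_{j\le m}e_{j1}e(\alpha^j)w_j .$$
*Then $\mathbb E\,V^*V=t1$. After enlarging the probability space, there is a random unitary $u\in N$ satisfying the operator inequalities*
$$\mathbb E|pu-V|^2\le16t^2,\qquad\mathbb E|pu|^2\le4t .$$

*Proof.* Put $a_j=e(\alpha^j)w_j$. Then $a_ja_j^*=e_{11}$, and the $q_j=a_j^*a_j$ are independent projections with mean $\frac1n1$. Since $V^*V=\sum_jq_j$, the first assertion follows.

Let $H=VV^*-p=\sum_{j\ne k}e_{j1}a_ja_k^*e_{1k}$. Then
$$\tau(H^2)=\sum_{j\ne k}\tau(q_jq_k),\qquad V^*H^2V=\sum_k\ \sum_{j,l\ne k}q_jq_kq_l .$$
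Hence $\mathbb E\tau(H^2)\le t^2$. Separating the terms with $j=l$ gives $\mathbb E\,V^*H^2V\le t^2+t^3\le2t^2$.

Let $U$ be the polar part of $V$, cut down to the spectral projection $1_{[1/2,\infty)}(|V|)$. For $x\ge0$ we have
$$\big(x-1_{[1/2,\infty)}(x)\big)^2\le2x^2(x^2-1)^2 .$$
Since $HV=V(V^*V-1)$, this gives $|U-V|^2\le2V^*H^2V$. Thus $\mathbb E|U-V|^2\le4t^2$.

The projection $p-UU^*$ is the spectral projection of $VV^*\in pNp$ for $[0,1/4)$. Its trace $\theta$ therefore satisfies $\theta\le2\tau(H^2)$, so $\mathbb E\theta\le2t^2$.

If $\theta>0$, then $1-U^*U$ dominates at least $1/(2\theta)$ mutually orthogonal projections of trace $\theta$. Pick one of them uniformly at random, and let $U'$ be a partial isometry from it onto $p-UU^*$. If $\theta=0$, put $U'=0$. Then $\mathbb E|U'|^2\le2\,\mathbb E\theta\le4t^2$.

The partial isometry $U+U'$ has range $p$, so it equals $pu$ for some unitary $u$. Both inequalities now follow from $|x+y|^2\le2|x|^2+2|y|^2$. $\square$

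**3.4. Theorem.** *For every $0<c\le1$ there is $\gamma>0$ with the following property. If $N$ is $c$-singular and $\rho$ is a self-adjoint trace class operator on $L^2N$ with $\operatorname{Tr}\rho=0$, then there are dyadic subfactors $C_0,C_1\subset N$ of the same size such that*
$$\|\rho\|_{C_0,C_1}\le(1-\gamma)\|\rho\|_{\rm Tr}.$$

*Proof.* Let $t$ be a power of $1/2$ with $60\sqrt t\le c/20$. We show that $\gamma=ct^2/4$ works.

After scaling, $\rho=\rho_1-\rho_2$ and $\|\rho\|_{\rm Tr}=2$, where $\rho_1,\rho_2$ are positive with trace $1$. By approximation, it suffices to prove
$$\|\rho_1-\rho_2\|_{C_0,C_1}\le2-ct^2\tag{3.4.1}$$
when each $\rho_i$ is a finite convex combination of operators $|\xi\rangle\langle\xi|$, with $\xi\in N$ and $\|\xi\|_2=1$. Let $L$ bound the operator norms of these $\xi$.

*Choice of the matrix algebras.* Put $\rho_0=|\hat1\rangle\langle\hat1|$. By Lemma 3.1, there are $w_1,\dots,w_K$ such that the operators $\bar\rho_i=K^{-2}\sum_{a,b}\rho_i^{w_a,w_b}$ satisfy
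$$\|\bar\rho_i-\bar\rho_0\|_{\rm Tr}\le c/20,\qquad i=1,2.\tag{3.4.2}$$
Choose $\varepsilon>0$ with
$$2L^2K^3\varepsilon/t+K^4\varepsilon/t^2\le(c/20)^2.$$
Apply Definition 2.4 to the average over the $K^2$ unitaries $w_aw_b$. We get $B_0,B_1$ of a common size $n$ and a projection $z$. We take $n$ so large that $s=tn/K$ is an integer.

On $\mathbb C^n\otimes\mathbb C^n$, the projection $z$ has rank at most $\varepsilon n^2$. So there is a projection $g\in\mathcal B(\mathcal E)$, of rank at most $d=K^2\varepsilon n^2$, such that $1\otimes1\otimes g$ fixes all the vectors $z(w_aw_b)$. Since $1\otimes1\otimes g$ commutes with $z$, we have $\|(1\otimes1\otimes g)(w_aw_b)\|_2\ge\|z(w_aw_b)\|_2$. With $\sigma=\Theta(\bar\rho_0)$, this gives
$$\operatorname{Tr}(g\sigma)\ge c.\tag{3.4.3}$$

*Sampling.* Identify $\{1,\dots,tn\}$ with the set of pairs $(a,j)$, where $a\le K$ and $j\le s$. Take independent random vectors $\alpha^{a,j},\beta^{b,k}$, and put
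$$V=\sum_{a,j}e_{(a,j),1}\,e(\alpha^{a,j})\,w_a,\qquad W=\sum_{b,k}w_b\,f(\beta^{b,k})\,f_{1,(b,k)} .$$
The matrix entries of $V\xi W$ are the vectors $e(\alpha^{a,j})w_a\xi w_bf(\beta^{b,k})$. Therefore
$$\Theta(|V\xi W\rangle\langle V\xi W|)=t^2K^{-2}\sum_{a,b}X_{a,b},$$
where $X_{a,b}$ is the operator $X$ of Lemma 3.2 for the element $w_a\xi w_b$. By that lemma and the choice of $\varepsilon$,
$$\mathbb E\big\|g\big(\Theta(\rho_i^{V,W})-t^2\Theta(\bar\rho_i)\big)\big\|_{\rm Tr}\le ct^2/20,\qquad i=1,2.\tag{3.4.4}$$

*Passing to unitaries.* Let $p=\sum_{j\le tn}e_{jj}$ and $q=\sum_{j\le tn}f_{jj}$. Apply Lemma 3.3 to $V$ and, independently, to $W^*$. Call the resulting unitaries $u$ and $v^*$.

If $x,y$ are independent random elements of $N$, then
$$\mathbb E\|x\xi y\|_2^2\le\|\mathbb E\,x^*x\|\;\|\mathbb E\,yy^*\|\;\|\xi\|_2^2 .$$
For a unit vector $\xi$, the random vectors $pu\xi vq$ and $V\xi W$ thus have root mean square norms at most $4t$ and $t$. Their difference is $(pu-V)\xi vq+V\xi(vq-W)$, which has root mean square norm at most $12t^{3/2}$. By the Cauchy–Schwarz inequality,
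$$\mathbb E\|\rho_i^{pu,vq}-\rho_i^{V,W}\|_{\rm Tr}\le60t^{5/2}\le ct^2/20 .\tag{3.4.5}$$

Put $\sigma_i=\Theta(\rho_i^{pu,vq})$ and $\Delta_i=\|g(\sigma_i-t^2\sigma)\|_{\rm Tr}$. By (3.4.2), (3.4.4) and (3.4.5), we have $\mathbb E\Delta_i\le3ct^2/20$. Fix an outcome for which $\Delta_1+\Delta_2\le ct^2/3$.

*The contraction.* Let $C_0=u^*B_0u$ and $C_1=vB_1v^*$, so that
$$\|\rho_1-\rho_2\|_{C_0,C_1}=\|\Theta(\rho_1^{u,v})-\Theta(\rho_2^{u,v})\|_{\rm Tr}.$$
The operator $\sigma_i$ consists of some of the terms in the sum that defines $\Theta(\rho_i^{u,v})$. Hence $\Theta(\rho_i^{u,v})-\sigma_i$ is positive, with trace $1-\operatorname{Tr}\sigma_i$. Decomposing $\sigma_1-\sigma_2$ into blocks with respect to $g$ gives
$$\|\sigma_1-\sigma_2\|_{\rm Tr}\le2(\Delta_1+\Delta_2)+\operatorname{Tr}\big((1-g)(\sigma_1+\sigma_2)\big).$$
Also $\operatorname{Tr}(g\sigma_i)\ge ct^2-\Delta_i$, by (3.4.3). Therefore
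$$\|\rho_1-\rho_2\|_{C_0,C_1}\le2-\operatorname{Tr}\big(g(\sigma_1+\sigma_2)\big)+2(\Delta_1+\Delta_2)\le2-2ct^2+3(\Delta_1+\Delta_2).$$
This proves (3.4.1). $\square$

**3.5. Corollary.** *If there is $c>0$ such that $M^{1/2^k}$ is $c$-singular for all $k\ge0$, then $M$ is tight.*

*Proof.* Let $(\rho_k)$ be a sequence that is dense among the self-adjoint trace class operators on $L^2M$ with trace zero, and in which each term appears infinitely often. Starting from $B_0^0=B_1^0=\mathbb C$, we construct increasing sequences of dyadic subfactors $B_0^k,B_1^k$, of equal sizes, such that
$$\|\rho_k\|_{B_0^{k+1},B_1^{k+1}}\le(1-\gamma)\|\rho_k\|_{B_0^k,B_1^k}.\tag{3.5.1}$$

Suppose $B_0^k,B_1^k$ have size $n$, and form $\mathcal E$ and $\Theta$ as above. The algebras $(B_0^k)'\cap M\simeq e_{11}Me_{11}$ and $(B_1^k)'\cap M\simeq f_{11}Mf_{11}$ act on $\mathcal E$ from the left and from the right. Since $e_{11}\sim f_{11}$, this bimodule can be identified with the standard bimodule of $M^{1/n}$.

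Theorem 3.4, applied to $\Theta(\rho_k)$, gives dyadic subfactors $C_i\subset(B_i^k)'\cap M$. Put $B_i^{k+1}=B_i^k\vee C_i$. The commutant of the new pair is the commutant of $C_0\vee C_1^{op}$ in $\mathcal B(\mathcal E)$, so (3.5.1) holds.

The algebras $R_i=\bigvee_kB_i^k$ are hyperfinite II₁ factors. For any $\rho$, the norms $\|\rho\|_{B_0^k,B_1^k}$ decrease with $k$. So (3.5.1) implies that every $\operatorname{Tr}(\rho_k\,\cdot)$ vanishes on $(R_0\vee R_1^{op})'$. By density, this commutant is $\mathbb C1$. $\square$

*Proof of Theorem 0.1.* In an irreducible bimodule the vector $\hat1$ is cyclic, so $(1)\Rightarrow(2)\Rightarrow(3)$. A sub-bimodule of a finitely generated Hilbert bimodule is finitely generated, and $(L^2P\,\overline\otimes\,L^2Q)^{\oplus\infty}$ is not. So $(3)\Rightarrow(4)$.

If $M$ is non-amenable, then $(4)\Rightarrow(5)$ is 1.3.2°. If $M$ is amenable, then (5) holds by 1.3.1° with $P=Q=M$, since ${}_ML^2M_M$ has no coarse part.

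Assume (5). By Lemma 1.2 and Corollary 2.5, all the factors $M^{1/n}$ are $c$-singular for a single $c>0$. Corollary 3.5 then gives (1). $\square$

Note that tightness passes to amplifications: one tensors $R_0$ and $R_1$ with a matrix algebra and cuts them by projections of equal trace.

*Proof of Corollary 0.3.* $1^\circ$ If $Q$ is quasi-regular, then ${}_QL^2M_Q$ is spanned by sub-bimodules of finite right dimension. If $Q$ is diffuse, a coarse bimodule has no such sub-bimodule other than $0$. So condition (4) of Theorem 0.1 holds.

$2^\circ$ By [D69] and a standard perturbation argument, $M$ has a central sequence $(a_j)$ of mutually commuting self-adjoint unitaries with trace zero. Let $A$ be the abelian algebra they generate. Then $a_j\xi a_j\to\xi$ for all $\xi\in L^2M$. But $a_j\to0$ weakly, so $a_j\otimes a_j^{op}\to0$ weakly on the coarse part of ${}_AL^2M_A$. This coarse part is therefore zero, and (4) holds.

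$3^\circ$ and $4^\circ$ These factors are weakly thin. For $PGL_n(\mathbb Q)$, take $H_0=H_1$ to be the upper triangular subgroup and use the Bruhat decomposition.

$5^\circ$ Over a tight pair in a tensor factor, $L^2M$ is a multiple of an irreducible bimodule. It thus has no coarse part, and (4) holds.

For increasing unions, note that a member $R_1$ of a tight pair in a factor $N$ has $\kappa(R_1\subset N)\ge1$, by 1.3.1°. By Corollary 2.5, all tight factors are then $c$-singular for a universal $c$. Approximating unitaries in $\|\ \|_2$ shows that a factor generated by an increasing sequence of tight subfactors is $(c/2)$-singular. Its corners are of the same form, so Corollary 3.5 applies. $\square$

*Proof of Corollary 0.4.* We use the following theorem of Hayes [Ha15] on the 1-bounded entropy $h$. If $Q\subset M$ is diffuse and AFD, and $M$ is generated by elements orthogonal to the coarse part of ${}_QL^2M_Q$, then $h(M)\le0$.

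Suppose $M$ is tight. Write $M=\mathbb M_2(N)$, take a tight pair $R_0,R_1\subset N$, and put $Q=R_0\oplus R_1$. The corner $e_{12}\otimes N$ generates $M$ and is orthogonal to the coarse part, so $h(M)\le0$.

Thus a factor with $h(M)>0$ is not tight, and Theorem 0.1 shows that all its AFD subalgebras are compressible. Amenable subalgebras are AFD by [C76]. Finally, $h(L\mathbb F_t)=\infty$ for $1<t\le\infty$ (see [Ha15]). $\square$

## 4. Further remarks and problems

**4.1. Tightness and single generation.** Popa conjectured that $M$ is tight whenever all its amplifications are singly generated [P19b]. The preprint [OAI26] shows that every separable II₁ factor is singly generated. Together with [GP96], this rules out such a description of tightness. Our arguments do not use [OAI26].

The proofs above give a local criterion instead: $M$ is tight if and only if its corners $M^{1/2^k}$ are $c$-singular for a single $c>0$. By 0.3.3°, the tight factors include the thin factors without Cartan subalgebras constructed in [KV19].

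**4.2. Compressibility and exact freeness.** The wFC conjecture (3.2.1 in [P25]) asks for more than Corollary 0.4, namely for a diffuse subalgebra that is free independent from a given amenable one. Our method produces norm estimates and does not produce exact freeness. Theorem 0.1 suggests asking the question in its natural generality. If $M$ is not tight, is every AFD subalgebra of $M$ free independent from some diffuse subalgebra?

**4.3. Test cases.** By Theorem 0.1, proving tightness now requires only one non-compressible AFD subalgebra. We do not know whether $L\mathbb F_2\,\overline\otimes\,L\mathbb F_2$ has one. It cannot be of the form $Q_1\,\overline\otimes\,Q_2$, since by Corollary 0.4 such algebras are compressed by tensor products of averages. We also leave open the cases of $L(SL_3(\mathbb Z))$ and of the factors of hyperbolic groups with property (T).
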